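\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{question}[lemma]{Question}

\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\length}{length}

\title{Non-positively curved discs are minimal fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Haslegrave proved that disc triangulations with internal degrees at least $6$ can be told apart by their boundary distances. We show that such a triangulation $T$ has the fewest vertices and the fewest faces among all triangulated surfaces, of any genus and with any degrees, whose boundary distances are at least those of $T$. Moreover, no other such surface has as few faces. The same holds for quadrangulations with internal degrees at least $4$. A continuous version of the argument proves the minimal filling conjecture of Burago and Ivanov for Riemannian surfaces of non-positive curvature, with no restriction on the topology of the competitor.
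\end{abstract}

\section{Introduction}\label{sec:intro}
Let $T$ be a \textit{disc triangulation}, that is, a simple plane graph whose outer face is bounded by a cycle $C$ and whose other faces are triangles. What do the distances between vertices of $C$ tell us about $T$? Confirming a conjecture of Benjamini, Haslegrave \cite{Has} showed that two disc triangulations with the same boundary distances are isomorphic, provided that in both of them every internal vertex has degree at least $6$. He proved the same for disc quadrangulations with internal degrees at least $4$.

These results compare $T$ only with other members of its own class. Some restriction is unavoidable, because extra vertices can be hidden inside a face without affecting any distance. Hiding vertices costs faces, however. We show that every other way of matching, or even exceeding, the boundary distances of $T$ also costs faces, with no assumption on the degrees or the topology of the competitor.

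A \textit{triangular filling} of $C$ is a finite connected graph $M$ containing $C$, possibly with loops and parallel edges, together with a finite list of closed walks of length $3$, called its faces. We require that the faces between them traverse each edge of $C$ an odd number of times, and each other edge a positive even number of times. Every compact connected triangulated surface with boundary $C$, orientable or not, is an example. A \textit{quadrangular filling} is defined in the same way using walks of length $4$; it need not be bipartite. We say that $M$ \textit{dominates} $T$ if $d_M(x,y)\geq d_T(x,y)$ for all vertices $x,y$ of $C$.

\begin{theorem}\label{main:tri}
Let $T$ be a disc triangulation with boundary $C$ whose internal vertices have degree at least $6$, and let $M$ be a triangular filling of $C$ which dominates $T$. Then $M$ has at least as many vertices and at least as many faces as $T$. If the numbers of faces are equal, then there is an isomorphism from $M$ to $T$ which fixes $C$ and preserves faces.
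\end{theorem}
\begin{theorem}\label{main:quad}
Let $Q$ be a disc quadrangulation with boundary $C$ whose internal vertices have degree at least $4$, and let $M$ be a quadrangular filling of $C$ which dominates $Q$. Then $M$ has at least as many vertices and at least as many faces as $Q$. If the numbers of faces are equal, then there is an isomorphism from $M$ to $Q$ which fixes $C$ and preserves faces.
\end{theorem}

The two main theorems of \cite{Has} follow at once. Two discs with the same boundary distances have the same boundary cycle \cite[Lemma 1.3]{Has}, and each dominates the other. If both satisfy the degree condition, they therefore have equally many faces and are isomorphic. Note also that the bounds on vertices do not follow from those on faces, since the Euler characteristic of $M$ is unrestricted.

Haslegrave's theorems have been extended to CAT(0) cube complexes \cite{HSTT,CC} and to systolic and Helly complexes \cite{BCC25}, in each case by reconstructing a complex known to lie in the class. Very recently, Blufstein, Chalopin and Chepoi showed that Helly complexes are minimal fillings \cite{BCC26}; see also \cite{Blu26}. Our graphs are not Helly in general, as a single quadrangle or a triangle subdivided into four already shows. Discrete filling problems were studied by Cossarini \cite{Cos}, who obtained sharp inequalities for discs and M\"obius bands, and by Briggs and Wells \cite{BW}, who bounded the number of vertices in a triangulation of arbitrary topology that fills a cycle isometrically. The inequality for faces in Theorem \ref{main:quad} can also be deduced from the injectivity of the $\ell_1$ metric on $Q$ \cite{Epp}. That route is not available for triangulations.

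The corresponding continuous notion is due to Gromov \cite{Gro}. A compact Riemannian manifold is a \textit{minimal filling} if no manifold with the same boundary, and boundary distances at least as large, has smaller volume. Burago and Ivanov conjectured that every simple manifold is a minimal filling, and indeed the unique one; see \cite{BI10} and \cite[Conjectures 1.6 and $1.6^+$]{Iva10}. Minimality among orientable competitors is known for regions of Euclidean and hyperbolic space \cite{Gro,BCG} and for small perturbations of these \cite{BI10,BI13}. For a general simple surface, Ivanov \cite{Iva02} proved it when the competitor is a disc, and Chambers \cite{Cha} proved it up to a factor depending on the genus. Our method settles the conjecture for all surfaces of non-positive curvature.

\begin{theorem}\label{main:riem}
Let $D$ be a smooth compact Riemannian disc of non-positive curvature. Let $M$ be any smooth compact connected Riemannian surface, orientable or not, such that $\partial M=\partial D$ and $d_M(x,y)\geq d_D(x,y)$ for all $x,y\in\partial D$. Then $\area(M)\geq\area(D)$. If $\partial D$ is strictly convex, then equality holds only if there is an isometry from $M$ to $D$ fixing the boundary.
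\end{theorem}

The three proofs follow one plan. We cover the disc by straight curves and reproduce each curve inside $M$, in such a way that disjoint curves stay disjoint. The boundary distances force each copy to be at least as long as its original, while non-positive curvature limits how many copies can pass through one place.

Several of the ingredients are familiar. In the discrete case the curves are the strands of the medial graph. They are closely related to the alternating cuts used for these graphs by Chepoi, Dragan and Vax\`es \cite{CDV}, and to the walls of \cite{Cos}. Extending Lipschitz functions from the boundary and applying an inequality of Besicovitch type goes back to \cite{Gro}, and a Sperner-type parity argument like ours appears in \cite{BW}.

Throughout, the outer face of a plane graph is not counted as a face. We write $F(\cdot)$ for the number of faces, and a \textit{step} of a walk is one traversal of an edge.

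\section{Strands and ladders}\label{sec:strands}
In this section we develop the tools common to Theorems \ref{main:tri} and \ref{main:quad}, and prove the inequality for faces. Until the end of Section \ref{sec:quad}, $G$ is either $T$, in which case $r=3$, or $Q$, in which case $r=4$. The filling $M$ has faces of length $r$ and dominates $G$.

\subsection{Strands}
Make each face of $G$ a regular Euclidean $r$-gon with unit sides. The angle around each internal vertex is at least $2\pi$, so the resulting disc is a CAT(0) space \cite[Chapters II.4 and II.5]{BH}. Thus geodesics between given points are unique, local geodesics are geodesics, and the angles of a geodesic triangle sum to at most $\pi$.

In each face, join the midpoints of every two consecutive edges by a straight segment. We say that this segment \textit{cuts off} the common vertex of the two edges. At the midpoint of an internal edge, four segments form two crossing straight lines. Continuing straight at all such points assembles the segments into maximal curves, the \textit{strands}.

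Strands avoid the vertices and are local geodesics, hence geodesics. So each strand is a simple arc between the midpoints of two boundary edges, and its complement has two components, its \textit{sides}. Each edge is met by exactly two strands, and these are the only strands separating its ends. Two strands meet at most once, and only at the midpoint of an edge. The complement of the union of the strands consists of \textit{cells}, one containing each vertex and one in the middle of each face. A strand \textit{bounds} a cell if one of its segments lies on the boundary of that cell.

\begin{lemma}\label{cells}
The sides of a strand are convex. If $c$ is a cell and $y$ is a point outside its closure, then some strand bounding $c$ separates $y$ from $c$.
\end{lemma}
\begin{proof}
Suppose that a geodesic starts off a strand $\alpha$ and meets $\alpha$ before its final point. The disc is flat near $\alpha$, so the geodesic crosses $\alpha$ at the first meeting. By uniqueness of geodesics it does not meet $\alpha$ again, so its ends lie on opposite sides. This gives the first statement. For the second, take a geodesic from a point of $c$ to $y$.
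\end{proof}

Whenever a strand $\alpha$ is under discussion, we write $e_0,\ldots,e_m$ for the edges it meets, in order, and $\beta_j$ for the other strand meeting $e_j$. Thus $\alpha$ passes through $m\geq1$ faces, cutting off vertices on its two sides alternately. The edges $e_i$ with $i>j$ lie on one side of $\beta_j$, which we call the side \textit{ahead} of $\beta_j$. Those with $i<j$ lie on the other side, \textit{behind} $\beta_j$. We divide the $\beta_j$ into \textit{chains}. If $r=3$ there are two chains, according to the parity of $j$. If $r=4$ there is just one.

\begin{lemma}\label{parallel}
\begin{enumerate}[(i)]
\item Strands in the same chain are disjoint. Consequently no four strands meet pairwise if $r=3$, and no three do if $r=4$.
\item Let $v$ be an internal vertex of degree $n$, and let $a_0,\ldots,a_{n-1}$ be the strands cutting off $v$ in the faces around it, in cyclic order. Then $a_0$ and $a_k$ are disjoint for $3\leq k\leq n-3$ if $r=3$, and for $2\leq k\leq n-2$ if $r=4$.
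\end{enumerate}
\end{lemma}
\begin{proof}
Unfolding the faces along $\alpha$ into the plane shows that strands in the same chain make equal corresponding angles with $\alpha$. If two of them met, they would form with $\alpha$ a triangle with angle sum greater than $\pi$. Every strand meeting $\alpha$ lies in a chain, so (i) follows.

In (ii), the perpendiculars from $v$ to the segments of $a_0$ and $a_k$ which cut it off make an angle of at least $\pi$ on both sides. They therefore form a geodesic perpendicular to both strands, and the same argument applies.
\end{proof}

\subsection{Transferring strands to the filling}
Let $h$ be a function on the boundary which is $1$-Lipschitz with respect to $d_M$. We extend it to $M$ by averaging the two McShane extensions \cite{McS}:
\begin{equation}\label{eq:ext}
\hat h(p)=\tfrac12\min_{x\in C}\bigl(h(x)+d_M(x,p)\bigr)+\tfrac12\max_{x\in C}\bigl(h(x)-d_M(x,p)\bigr).
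\end{equation}
Then $\hat h$ is $1$-Lipschitz and agrees with $h$ on $C$. The reason for averaging is that, for every constant $c$, we have both
\begin{equation}\label{eq:mono}
\widehat{-h}=-\hat h\qquad\text{and}\qquad h_1\geq h_2+c\ \text{ on }C\ \Longrightarrow\ \hat h_1\geq\hat h_2+c\ \text{ on }M.
\end{equation}

\begin{lemma}\label{transfer}
For every vertex $p$ of $M$ and every strand $\alpha$ we can choose a side $\alpha(p)$ of $\alpha$ so that the following hold.
\begin{enumerate}[(i)]
\item If $x$ is a vertex of $C$, then $x\in\alpha(x)$.
\item If $\alpha$ and $\beta$ are disjoint and $\alpha\not\subset\beta(p)$, then $\beta\subset\alpha(q)$ whenever $q$ is $p$ or a neighbour of $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A$ and $A'$ be the two sides of a strand. For a vertex $v$ of $G$ put
\[
h_A(v)=\begin{cases}d_G(v,A')-\frac12&\text{if }v\in A,\\ \frac12-d_G(v,A)&\text{if }v\in A',\end{cases}
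\]
where distances are graph distances to the nearest vertex of the given side. Then $h_{A'}=-h_A$, and $h_A$ is $1$-Lipschitz for $d_G$. Since $M$ dominates $G$, we may extend its restriction to $C$ by \eqref{eq:ext}. Fix a vertex $o$ of $C$. Set $\alpha(p)=A$ if $\hat h_A(p)>0$, or if $\hat h_A(p)=0$ and $o\in A$. By \eqref{eq:mono} this selects exactly one side, and (i) holds.

For (ii), let $B=\beta(p)$ and let $A$ be the side of $\alpha$ containing $\beta$, so that $B\subset A$. No edge of $G$ joins $B$ to $A'$, since it would be met by both strands. Considering separately the vertices in $B$, in $A'$ and in neither, we obtain $h_A\geq h_B+1$. Hence
\[\hat h_A(q)\geq\hat h_B(q)+1\geq\hat h_B(p)\geq0.\]
If $\hat h_A(q)=0$ then $\hat h_B(p)=0$, and so $o\in B\subset A$. In every case $\alpha(q)=A$.
\end{proof}

We fix such a choice, and speak of $p$ as lying on the side $\alpha(p)$. A strand $\alpha$ \textit{cuts} an edge $pq$ of $M$ if $\alpha(p)\neq\alpha(q)$. It is \textit{close} to $p$ if $\alpha\subset\beta(p)$ for every strand $\beta$ disjoint from $\alpha$. Lemma \ref{transfer}(ii) has three immediate consequences, which we use freely.
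\begin{itemize}
\item A strand is close to both ends of every edge that it cuts.
\item Two strands which cut the same edge must meet.
\item If $\beta_i$ and $\beta_j$ are in the same chain, $i<j$, and $p$ is ahead of $\beta_j$, then $p$ and all its neighbours are ahead of $\beta_i$.
\end{itemize}
We say that $p$ \textit{copies} a cell $c$, or the vertex in $c$ if there is one, if $c\subset\alpha(p)$ for every $\alpha$. By Lemma \ref{cells}, $p$ copies at most one cell. Vertices of $C$ copy themselves.

\subsection{Ladders}
A strand $\alpha$ cuts an even number of the steps of each face of $M$. Group these steps into pairs, called \textit{passages} of $\alpha$; if four steps of a face are cut, use two pairs of consecutive steps.

Form a multigraph whose nodes are the edges of $M$ cut by $\alpha$, with a link for each passage. The degree of a node is the number of times it is traversed by faces, so the only nodes of odd degree are $e_0$ and $e_m$. Hence there is a path $e_0=g_0,g_1,\ldots,g_\ell=e_m$ in this multigraph. We fix one such path and call it the \textit{ladder} of $\alpha$, with \textit{rungs} $g_i$.

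Write $g_i=p_iq_i$, with all the $p_i$ on the same side of $\alpha$. In the face containing the passage from $g_i$ to $g_{i+1}$, the remaining $r-2$ steps form a walk from $p_i$ to $p_{i+1}$ and a walk from $q_i$ to $q_{i+1}$, one of which may be trivial. Concatenating these gives two walks, the \textit{banks}, of total length $(r-2)\ell$. Finally, let $\lambda(p)$ be the number of indices $j$ such that $p$ is ahead of $\beta_j$.

\begin{lemma}\label{ladder}
We have $\ell\geq m$. If $\ell=m$, then each step of each bank is cut by exactly one strand of each chain, and goes from behind that strand to ahead of it.
\end{lemma}
\begin{proof}
By Lemma \ref{transfer}(i), $\lambda(p_0)+\lambda(q_0)=1$ and $\lambda(p_\ell)+\lambda(q_\ell)=2m+1$. An edge of $M$ is cut by at most one strand of each chain, so each step increases $\lambda$ by at most the number of chains, which is $2/(r-2)$. Summing over both banks gives $2m\leq2\ell$, with equality only in the case described.
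\end{proof}

\begin{lemma}\label{faces}
We have $F(M)\geq F(G)$. If equality holds, then every face of $M$ contains exactly $r$ passages, every passage is used by a ladder, and every ladder has $\ell=m$.
\end{lemma}
\begin{proof}
We claim that a face of $M$ contains at most $r$ passages in total. If $r=3$, each strand cutting the face cuts two of its three steps. Any two such strands cut a common step and therefore meet, so there are at most three of them by Lemma \ref{parallel}(i). If $r=4$, the same lemma shows that each of the four steps is cut by at most two strands, giving at most four passages.

Each face of $G$ contains exactly $r$ segments of strands. Summing over all strands, we obtain
\[rF(M)\geq\sum\ell\geq\sum m=rF(G).\qedhere\]
\end{proof}

The next lemma reduces uniqueness to a statement about single edges.

\begin{lemma}\label{finish}
Suppose that $F(M)=F(G)$ and that the ends of every edge of $M$ copy the ends of an edge of $G$. Then there is an isomorphism from $M$ to $G$ which fixes $C$ and preserves faces.
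\end{lemma}
\begin{proof}
First note that every $r$-cycle of $G$ bounds a face. Indeed, Euler's formula for the disc enclosed by the cycle gives
\[\sum_{v\text{ internal}}(6-\deg v)+\sum_{v\text{ boundary}}(4-\deg v)=6\]
if $r=3$, and the same identity with $4,3,4$ in place of $6,4,6$ if $r=4$. Either identity forces all $r$ boundary vertices to have degree $2$ in that disc.

Sending each vertex of $M$ to the vertex it copies gives a graph homomorphism $\pi\colon M\to G$ fixing $C$. It sends each face of $M$ either to a face of $G$ or to a walk using every edge an even number of times. The faces of $M$ sum to $C$ modulo $2$, and the only set of faces of $G$ with this sum is the set of all faces. Since $F(M)=F(G)$, it follows that $\pi$ is a bijection on faces.

Thus exactly two steps of faces of $M$ lie over each internal edge of $G$, and exactly one over each boundary edge. Every edge of $M$ is traversed, and those outside $C$ at least twice, so $\pi$ is a bijection on edges. Finally, if two edges are consecutive in a face at a vertex $v$ of $G$, then their preimages share their end over $v$. All edges at $v$ are linked in this way, so $v$ has exactly one preimage.
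\end{proof}

\section{Disc triangulations}\label{sec:tri}
In this section we prove Theorem \ref{main:tri}, so $r=3$. We first treat the case of equality by following each ladder from the boundary. We then count vertices by a discharging argument.

\subsection{Equality}
\begin{lemma}\label{tri-equal}
If $F(M)=F(T)$, then the three vertices of every face of $M$ copy the three vertices of a face of $T$.
\end{lemma}
\begin{proof}
Fix a strand $\alpha$; by Lemma \ref{faces} its ladder has $\ell=m$. We show by induction that the ends of $g_j$ copy the ends of $e_j$. This is clear for $j=0$. Suppose it holds for some $j<m$. Write $e_j=uv$ and $e_{j+1}=uv'$, and let $p$ and $q$ be the ends of $g_j$ copying $u$ and $v$. Then $u$ is ahead of $\beta_j$ and $v$ is behind it. The edge $vv'$ is met by $\beta_j$ and $\beta_{j+1}$.

Consider the face containing the next passage. By Lemma \ref{ladder}, its bank step is cut by one strand of each chain, in the forward direction. These two strands and $\alpha$ all cut the face, so no other strand does. Since $\beta_j$ cuts $g_j$, it is one of the two. Hence the bank step starts behind $\beta_j$, and so goes from $q$ to some vertex $q'$. Thus $g_{j+1}=pq'$.

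Let $\beta_i$ be the second strand cutting $qq'$, so that $i\equiv j+1\pmod2$. As $q$ copies $v$, it is already ahead of $\beta_0,\ldots,\beta_{j-1}$, whence $i\geq j+1$. If $i>j+1$ then, since $q'$ is ahead of $\beta_i$, its neighbour $q$ is ahead of $\beta_{j+1}$, which is false. So $qq'$ is cut by exactly $\beta_j$ and $\beta_{j+1}$, and $q'$ copies $v'$.

This completes the induction, and shows that the face $pqq'$ copies the face $uvv'$. By Lemma \ref{faces}, every face of $M$ is used by some ladder.
\end{proof}

\subsection{Counting vertices}
A \textit{corner} is a face together with one of its vertices. Each corner is cut off by exactly one strand.

\begin{lemma}\label{tri-corner}
To each corner at an internal vertex $v$ of $T$, cut off by $\alpha$ say, we can assign a vertex $p$ of $M$ such that $\alpha$ is close to $p$, the pair $(p,\alpha)$ determines the corner, and $p$ copies no vertex other than $v$.
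\end{lemma}
\begin{proof}
Let the corner lie between $e_j$ and $e_{j+1}$. Both edges are internal, so $1\leq j\leq m-2$. The bank on the same side of $\alpha$ as $v$ starts behind $\beta_{j+1}$ and ends ahead of it. Choose a vertex $p$ of this bank which is behind $\beta_{j+1}$ and has a neighbour ahead of $\beta_{j+1}$. Then $p$ is ahead of $\beta_{j-1}$. It is an end of a rung, so $\alpha$ is close to it. The side $\alpha(p)$ determines the parity of $j$, and $\beta_{j+1}$ is the first strand of its chain that $p$ is behind. So $(p,\alpha)$ determines the corner.

Label the strands around $v$ as in Lemma \ref{parallel}(ii), with indices modulo $n=\deg(v)$, so that $a_0=\alpha$, $a_1=\beta_{j+1}$, $a_{-1}=\beta_j$ and $a_{-2}=\beta_{j-1}$. By construction $p$ lies on the same side as $v$ of each of $a_{-2}$, $a_0$ and $a_1$. Since $a_0$ is close to $p$, the same is true of $a_k$ for $3\leq k\leq n-3$.

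Suppose that $p$ copies a vertex $w\neq v$. By Lemma \ref{cells} some $a_k$ separates $w$ from $v$, and the only possibilities are $k=-1$ and $k=2$. In either case neither $a_{k-1}$ nor $a_{k+1}$ separates $w$ from $v$. Now $a_{k-1},a_k,a_{k+1}$ are the strands bounding the middle cell of the $k$th face around $v$, and none of them separates $w$ from that cell. This contradicts Lemma \ref{cells}.
\end{proof}

\begin{lemma}\label{six}
If a vertex $p$ of $M$ copies no vertex of $T$, then at most six strands are close to $p$.
\end{lemma}
\begin{proof}
We first observe that the vertices in any intersection of sides induce a connected subgraph of $T$. The intersection is open and convex, so any two vertices in it are joined within it by a path avoiding the midpoints of edges. In general position, such a path passes alternately through cells of vertices and cells of faces. Successive vertices whose cells it visits lie on a common triangle, so are equal or adjacent.

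Let $N$ be the set of strands close to $p$. If $\alpha\notin N$ then $\beta(p)\subsetneq\alpha(p)$ for some $\beta$, by Lemma \ref{transfer}(ii). So every side $\alpha(p)$ contains $\beta(p)$ for some $\beta\in N$. We may therefore choose a minimal set $S\subseteq N$ such that $\bigcap_{\alpha\in S}\alpha(p)$ contains no vertex. Clearly $\abs S\geq2$.

\emph{Any two members of $S$ meet.} Suppose that $\alpha,\beta\in S$ are disjoint, and let $A$ and $B$ be their sides other than $\alpha(p)$ and $\beta(p)$. As both strands are close to $p$, the sides $A$ and $B$ are disjoint and no edge joins them. Consider the set of vertices lying in $\gamma(p)$ for all $\gamma\in S\setminus\{\alpha,\beta\}$. It is contained in $A\cup B$, and by minimality it meets both $A$ and $B$. But it is connected, a contradiction. Hence $\abs S\in\{2,3\}$.

\emph{Each $\zeta\in N\setminus S$ meets at least two members of $S$.} Otherwise $\zeta$ is disjoint from every member of $S$ except possibly one, $\gamma$. Since $\zeta$ is close to $p$, every edge met by $\zeta$ lies in $\alpha(p)$ for each $\alpha\in S\setminus\{\gamma\}$. Both ends of every such edge therefore lie outside $\gamma(p)$. It follows that $\zeta$ is disjoint from $\gamma$ and is not contained in $\gamma(p)$, contradicting $\zeta\in N$.

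Finally, a chain contains at most two members of $N$. If it contained three, the side of the middle one on which $p$ lies would have to contain both of the others. So each strand meets at most four members of $N$. Counting meetings between $S$ and $N\setminus S$ gives
\[2\abs{N\setminus S}\leq\abs S\,(5-\abs S)=6,\]
and so $\abs N\leq6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:tri}]
The statements about faces follow from Lemmas \ref{faces}, \ref{finish} and \ref{tri-equal}. For vertices, let each corner at an internal vertex $v$ of $T$ send charge $1/\deg(v)$ to the vertex of $M$ assigned to it by Lemma \ref{tri-corner}. The total charge is the number of internal vertices of $T$.

A vertex which copies a vertex $w$ receives charge only from corners at $w$. So it receives at most $1$, and nothing if it lies on $C$. Any other vertex receives at most $1/6$ for each strand close to it, and so at most $1$ by Lemma \ref{six}. Hence $M$ has at least as many vertices outside $C$ as $T$ does.
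\end{proof}

\section{Disc quadrangulations}\label{sec:quad}
In this section we prove Theorem \ref{main:quad}, so $r=4$. There is now a single chain, so $\lambda$ changes by at most $1$ along each edge of $M$. A vertex with $\lambda=k$ is ahead of precisely $\beta_0,\ldots,\beta_{k-1}$.

\begin{lemma}\label{quad-equal}
If $F(M)=F(Q)$, then the ends of every edge of $M$ copy the ends of an edge of $Q$.
\end{lemma}
\begin{proof}
By Lemma \ref{faces} every face contains four passages, so every edge of $M$ is cut by exactly two strands. All passages are used by ladders, so every edge is a rung. It therefore suffices to show, by induction along each ladder, that the ends of $g_j$ copy those of $e_j$.

Suppose this holds for some $j<m$. Write $e_j=uv$ and $e_{j+1}=uv'$, and let the ends $p,q$ of $g_j$ copy $u,v$. Then $\lambda(p)=j+1$ and $\lambda(q)=j$. By Lemma \ref{ladder}, each of the two bank steps belonging to the next passage increases $\lambda$ by $1$. They cannot both be on the bank through $p$, since $\lambda$ would then differ by $3$ across $g_{j+1}$.

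Suppose there is one on each bank. Then $\alpha$ cuts two opposite steps of the face, so it is close to all four of its vertices. The two strands cutting the bank step at $p$ are different from $\alpha$, and closeness forces both of them to meet $\alpha$. They also meet each other, contradicting Lemma \ref{parallel}(i).

So both steps are on the bank through $q$, and $g_{j+1}=pq'$ with $\lambda(q')=j+2$. This edge is cut by $\alpha$ and $\beta_{j+1}$, and hence by no other strand. These are the two strands separating $u$ from $v'$, so $q'$ copies $v'$.
\end{proof}

\begin{lemma}\label{quad-cell}
Let $c$ be the cell of a face or of an internal vertex of $Q$, and let $p$ be a vertex of $M$. If $c\subset\alpha(p)$ for every strand $\alpha$ bounding $c$, then $p$ copies $c$.
\end{lemma}
\begin{proof}
Let $\zeta$ be a strand not bounding $c$; it misses the closure of $c$. We claim that some strand bounding $c$ separates the whole of $\zeta$ from $c$. By Lemma \ref{cells}, a strand $\alpha$ bounding $c$ separates some point of $\zeta$ from $c$. If $\alpha$ misses $\zeta$, we are done. Otherwise their meeting point is separated from $c$ by another strand $\beta$ bounding $c$. Then $\beta$ meets $\alpha$, so it misses $\zeta$ by Lemma \ref{parallel}(i), proving the claim.

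Let $\gamma$ be the strand given by the claim. Since $\zeta\not\subset\gamma(p)$, Lemma \ref{transfer}(ii) gives $\gamma\subset\zeta(p)$, and hence $c\subset\zeta(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:quad}]
The statements about faces follow from Lemmas \ref{faces}, \ref{finish} and \ref{quad-equal}. For vertices, consider a corner of a face $\Delta$ at an internal vertex $v$, cut off by $\alpha$ between $e_j$ and $e_{j+1}$. The ends of the rungs of $\alpha$ induce a connected subgraph of $M$, on which $\lambda$ takes the values $0$ and $m+1$. So one of them, $p$, has $\lambda(p)=j+1$. Then $\alpha$ is close to $p$, and $p$ lies on the same side of $\beta_j$ and of $\beta_{j+1}$ as both $v$ and the cell of $\Delta$.

Apart from $\alpha$, $\beta_j$ and $\beta_{j+1}$, every strand bounding the cell of $v$ is disjoint from $\alpha$, by Lemma \ref{parallel}(ii). So is the fourth strand bounding the cell of $\Delta$, by Lemma \ref{parallel}(i) applied along $\beta_j$. Since $\alpha$ is close to $p$, Lemma \ref{quad-cell} shows that $p$ copies $v$ if $v\in\alpha(p)$, and copies the cell of $\Delta$ otherwise.

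Let the corner send charge $1/\deg(v)\leq1/4$ to $p$. Each vertex of $M$ copies at most one cell, so it receives total charge at most $1$, and vertices of $C$ receive nothing. The total charge is the number of internal vertices of $Q$, and the result follows.
\end{proof}

\section{Riemannian discs}\label{sec:riem}
In this section we prove Theorem \ref{main:riem}. Geodesics take the place of strands, and the geodesics crossing a given one at a fixed angle take the place of a chain. Write $C=\partial D$. Until the final proof, we assume that $D$ is a region in a complete simply connected surface $X$ of curvature $K\leq0$. Note that $d_M\geq d_D\geq d_X$ on $C$.

Let $\mu$ be the Liouville measure on the space of complete oriented geodesics of $X$, and let $\Gamma$ be the compact set of those meeting $D$. We need two standard facts \cite{San}. First, let $\alpha$ be a unit-speed geodesic, and let $\gamma_{t,\theta}$ be the geodesic through $\alpha(t)$ at angle $\theta$ to $\alpha$, where $\theta\in(0,2\pi)\setminus\{\pi\}$. These geodesics form an open set $V_\alpha$, on which $d\mu=\abs{\sin\theta}\,dt\,d\theta$. Secondly, we have Santal\'o's formula
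\begin{equation}\label{eq:santalo}
\int_\Gamma\length(\gamma\cap\operatorname{int}D)\,d\mu(\gamma)=2\pi\area(D).
\end{equation}

For an oriented geodesic $\gamma$, let $h_\gamma$ be the signed distance from $\gamma$ in $X$, positive on the left. Let $H_\gamma\colon M\to\R$ be the extension of $h_\gamma|_C$ given by \eqref{eq:ext}. It is $1$-Lipschitz, and $H_\gamma(p)$ is jointly continuous in $\gamma$ and $p$. We think of the zero set of $H_\gamma$ as the copy of $\gamma$ in $M$.

\begin{lemma}\label{riem-parallel}
Let $p\in M$.
\begin{enumerate}[(i)]
\item If $\gamma$ and $\gamma'$ are disjoint, then $H_\gamma(p)$ and $H_{\gamma'}(p)$ are not both zero.
\item For fixed $\alpha$, $\theta$ and $\delta>0$, the set of $t$ with $\abs{H_{\gamma_{t,\theta}}(p)}<\delta$ has measure at most $2\delta/\abs{\sin\theta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), reversing a geodesic changes only the sign of $H$, by \eqref{eq:mono}. So we may assume that the left side of $\gamma'$ is contained in that of $\gamma$. Then $h_\gamma>h_{\gamma'}$ on the compact set $C$, and \eqref{eq:mono} gives $H_\gamma>H_{\gamma'}$.

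For (ii), varying $t$ gives a Jacobi field along $\gamma_{t,\theta}$. The initial direction of $\gamma_{t,\theta}$ is parallel along $\alpha$, so the leftward normal component $y$ of this field satisfies
\[y(0)=-\sin\theta,\qquad y'(0)=0,\qquad y''=-Ky.\]
As $K\leq0$, the function $y$ has constant sign and $\abs y\geq\abs{\sin\theta}$ everywhere. By the first variation formula, $\frac{\partial}{\partial t}h_{\gamma_{t,\theta}}(x)$ is the value of $-y$ at the point of $\gamma_{t,\theta}$ nearest to $x$. Thus $h_{\gamma_{t,\theta}}(x)$ is monotone in $t$ with slope at least $\abs{\sin\theta}$ in absolute value, in a direction independent of $x$. By \eqref{eq:mono}, the same is true of $H_{\gamma_{t,\theta}}(p)$.
\end{proof}

The next lemma is the analogue of the bound on the number of passages in a face. Put
\[L_\delta(p)=\{\gamma\in\Gamma:\abs{H_\gamma(p)}<\delta\},\qquad w_\delta(p)=\frac{\mu(L_\delta(p))}{2\delta}.\]

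\begin{lemma}\label{density}
The quantity $w_\delta(p)$ is bounded uniformly in $p$ and $\delta$, and $\limsup_{\delta\to0}w_\delta(p)\leq2\pi$ for every $p\in M$.
\end{lemma}
\begin{proof}
Integrating Lemma \ref{riem-parallel}(ii) over $\theta$ gives $\mu(L_\delta(p)\cap V_\alpha)\leq2\pi\cdot2\delta$ for every $\alpha$. Finitely many of the sets $V_\alpha$ cover $\Gamma$, which gives the uniform bound.

Let $L=\{\gamma\in\Gamma:H_\gamma(p)=0\}$. By compactness, any open set containing $L$ contains $L_\delta(p)$ for all small $\delta$. In particular we may assume that $L$ is non-empty; choose $\alpha\in L$. By Lemma \ref{riem-parallel}(i), every member of $L$ either lies in $V_\alpha$ or is $\alpha$ up to orientation.

Fix a geodesic $\beta$ perpendicular to $\alpha$ and a small $\eta>0$. Let $U$ be the open set of geodesics crossing $\beta$ at an angle within $\eta$ of $\pi/2$ or $3\pi/2$. Then $L\subset V_\alpha\cup U$, and Lemma \ref{riem-parallel}(ii) applied to $\beta$ gives $\mu(L_\delta(p)\cap U)\leq4\eta\cdot2\delta$. Hence $w_\delta(p)\leq2\pi+4\eta$ for all small $\delta$.
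\end{proof}

We also need the analogue of Lemma \ref{ladder}. Put
\[b_\delta(\gamma)=\frac{1}{2\delta}\area\{p\in M:\abs{H_\gamma(p)}<\delta\},\qquad b(\gamma)=\liminf_{n\to\infty}b_{1/n}(\gamma).\]

\begin{lemma}\label{riem-length}
We have $b(\gamma)\geq\length(\gamma\cap\operatorname{int}D)$. If $\gamma$ meets $C$ in exactly two points $x$ and $y$, crossing it at both, then $b(\gamma)\geq d_M(x,y)$.
\end{lemma}
\begin{proof}
Let $f\colon M\to\R$ be $1$-Lipschitz, and let $\Psi=(H_\gamma,f)\colon M\to\R^2$. The Jacobian of $\Psi$ is at most $1$ almost everywhere, so $\Psi$ does not increase area. Since $C$ is null-homologous modulo $2$ in $M$, the image of $\Psi$ contains every point about which $\Psi|_C$ has odd winding number. So if all points of $(-\delta,\delta)\times I$ have odd winding number, then $b_\delta(\gamma)$ is at least the measure of $I$.

For the first statement, let $\tau(z)$ be the arclength parameter of the point of $\gamma$ nearest to $z\in X$. Since $K\leq0$, the function $\tau$ is $1$-Lipschitz and $(h_\gamma,\tau)\colon X\to\R^2$ is a homeomorphism. Take $f=\hat\tau$. Then $\Psi|_C$ is a simple closed curve enclosing the image of $\operatorname{int}D$. For any compact $J\subset\gamma\cap\operatorname{int}D$ we may therefore take $I=\tau(J)$ once $\delta$ is small enough.

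For the second, take $f=d_M(x,\cdot)$ and put $\rho=d_M(x,y)$. The curve $\Psi|_C$ consists of two arcs from $(0,0)$ to $(0,\rho)$, whose interiors lie on opposite sides of the vertical axis. For any $\eta>0$ we may therefore take $I=[\eta,\rho-\eta]$ once $\delta$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:riem}]
First keep the assumption that $D\subset X$. By Fubini's theorem, $\int_\Gamma b_\delta\,d\mu=\int_Mw_\delta$. Apply Fatou's lemma on the left, and the reverse Fatou lemma with Lemma \ref{density} on the right. This gives
\[\int_\Gamma b\,d\mu\leq2\pi\area(M).\]
Lemma \ref{riem-length} and \eqref{eq:santalo} now give $\area(D)\leq\area(M)$.

If $C$ is strictly convex, the second part of Lemma \ref{riem-length} gives more. Let $y(x,\theta)$ be the exit point of the geodesic entering $D$ at $x$ at angle $\theta$ to $C$. In the coordinates $(x,\theta)$ the Liouville measure is $\sin\theta\,d\theta\,dx$, where $dx$ is arclength in $D$. Hence
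\begin{equation}\label{eq:strong}
\int_C\int_0^\pi d_M\bigl(x,y(x,\theta)\bigr)\sin\theta\,d\theta\,dx\leq2\pi\area(M).
\end{equation}

We next remove the assumption on $D$. Use isothermal coordinates to write its metric as $e^{2u}\abs{dz}^2$ on the closed unit disc. The function $u$ is subharmonic and smooth up to the boundary, so extends smoothly a little beyond it. For $\varepsilon>0$, the function $u_\varepsilon=u+\varepsilon(\abs z^2-1)$ is strictly subharmonic on $\{\abs z\leq R\}$ for some $R>1$. Choose a smooth convex function $\chi$ on $[0,R)$ which vanishes on $[0,1]$ and satisfies $\chi(t)\geq-\log(R-t)$ near $R$. Then
\[e^{2u_\varepsilon(z)+2\chi(\abs z)}\abs{dz}^2\]
is a complete metric of non-positive curvature on $\{\abs z<R\}$.

Let $D_\varepsilon$ be the closed unit disc with this metric. Since $u_\varepsilon\leq u$ there, we have $d_M\geq d_{D_\varepsilon}$ on $C$, and so $\area(M)\geq\area(D_\varepsilon)$. Letting $\varepsilon\to0$ gives $\area(M)\geq\area(D)$.

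Finally, suppose that $C$ is strictly convex in $D$. Then $D$ is simple, so its geodesics are shortest paths and leave $D$ transversally. For small $\varepsilon$ the boundary of $D_\varepsilon$ is also strictly convex, and its exit points converge to those of $D$. Hence \eqref{eq:strong} holds for $D$, by bounded convergence. By Santal\'o's formula, replacing $d_M$ by $d_D$ on the left of \eqref{eq:strong} gives exactly $2\pi\area(D)$. So if the areas are equal, then continuity and $d_M\geq d_D$ force $d_M=d_D$ on all of $C\times C$.

It remains to quote the boundary rigidity of simple surfaces: a compact Riemannian surface with the same boundary and boundary distances as a simple surface is isometric to it, by an isometry fixing the boundary. This is the theorem of Pestov and Uhlmann \cite{PU}, combined with the fact that simplicity can be read off from the boundary distances \cite[Section 1.2]{Iva10}. For non-positive curvature it goes back to Croke \cite{Cro}.
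\end{proof}

\section{Mixed faces and positive curvature}
The hypotheses on $T$ and $Q$ cannot simply be relaxed. Gluing an icosahedron into a face of $T$, or a cube into a face of $Q$, gives a disc with minimum internal degree $5$ or $3$ that is dominated by a smaller one \cite{Has}. Nor does uniqueness extend to discs of non-positive curvature with both kinds of face. The two non-isomorphic examples in \cite[Section 4]{Has} have the same boundary distances, and also the same numbers of triangles and of quadrangles.

However, positive curvature need not destroy minimality. Strands can be defined in any disc triangulation, and in the wheel with five spokes they are still simple arcs, any two meeting at most once. This is a natural discrete version of simplicity. Our proof does not apply to it, because more than three strands may meet pairwise.

\begin{question}
Let $T$ be a disc triangulation whose strands are simple arcs, any two of which meet at most once. Must every triangular filling which dominates $T$ have at least as many faces as $T$?
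\end{question}

The Riemannian counterpart is the Burago--Ivanov conjecture for simple surfaces with some positive curvature. It would imply Gromov's conjecture that the hemisphere is a minimal filling, and our results do not settle it.

\end{document}
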